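# The $2^{O(k^2)}$ algorithm for treedepth is optimal under ETH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether an $n$-vertex graph has treedepth at most $k$ can be decided in time $2^{O(k^2)}n$. It has been open whether time $2^{O(k)}n^{O(1)}$ is possible. We show that even $2^{o(k^2)}n^{O(1)}$ is impossible under the Exponential Time Hypothesis (ETH). We also show that treedepth is W[1]-hard parameterized by treewidth, and that the known running time $n^{O(\mathrm{tw}^2)}$ is optimal under ETH. The starting point is a non-uniform version of the adjoining construction of Barrus and Sinkovic.

## 1. Introduction

A *ranking* of a graph assigns positive integers to its vertices so that every connected subgraph has a unique vertex of highest rank. The *treedepth* $\mathrm{td}(G)$ is the least number of ranks in a ranking of $G$. The problem TREEDEPTH asks, given an $n$-vertex graph $G$ and an integer $k$, whether $\mathrm{td}(G)\le k$. We write tw and pw for treewidth and pathwidth.

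### Previous results

Reidl, Rossmanith, Sánchez Villaamil and Sikdar [11] solve TREEDEPTH in time $2^{O(k\cdot \mathrm{tw}(G))}n^{O(1)}$, and in time $2^{O(k^2)}n$. Nadara, Pilipczuk and Smulewicz [10] achieve $2^{O(k^2)}n^{O(1)}$ in polynomial space. Bodlaender et al. [2] showed that the problem is polynomial on graphs of bounded treewidth. Since $\mathrm{td}=O((\mathrm{tw}+1)\log n)$, the algorithm of [11] gives time $n^{O(\mathrm{tw}^2)}$.

The best previous lower bound is due to Bonnet, Neuen and Sokołowski [4], who exclude time $2^{o(n)}$, and hence $2^{o(k)}n^{O(1)}$, under ETH. They call it "an outstanding open question" whether time $2^{O(k)}n^{O(1)}$ can be obtained. More recently, Bonnet [3] proved constant-factor inapproximability, and Kühn [9] proved NP-hardness, under Turing reductions, on subcubic planar graphs. These results leave the gap between $k$ and $k^2$ open. To my knowledge, it was also open whether TREEDEPTH is fixed-parameter tractable parameterized by treewidth.

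### New results

**Theorem 1.** Assume ETH. There is $\varepsilon>0$ such that TREEDEPTH cannot be solved in any of the following times:

- (a) $2^{\varepsilon k^2}\,n^{\varepsilon k+O(1)}$;
- (b) $f(p)\,n^{\varepsilon p^2+O(1)}$, where $f$ is any function and $p$ is the pathwidth or the treewidth of $G$;
- (c) $2^{o(k^{1+\gamma})}n^{O(1)}$ on instances of pathwidth $O(k^\gamma)$, for any fixed $0<\gamma\le1$.

So the exponents in $2^{O(k^2)}$, $n^{O(\mathrm{tw}^2)}$ and $2^{O(k\cdot\mathrm{tw})}$ are all optimal up to constant factors.

**Theorem 2.** TREEDEPTH is W[1]-hard parameterized by treewidth.

Theorem 1 follows from one unconditional reduction.

**Theorem 3.** Given a 3-CNF formula with $m$ clauses and an integer $3\le w\le\sqrt m$, one can construct in time $2^{O(w+m/w^2)}$ a graph $G$ of pathwidth $O(w)$ and an integer $k=\Theta(m/w)$ such that the formula is satisfiable if and only if $\mathrm{td}(G)\le k$. All implied constants are absolute.

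### Method and credit

To construct critical graphs, Barrus and Sinkovic [1, Theorem 4.1] adjoin a critical graph of treedepth $r+1$ at every vertex of a critical host graph. This shifts all ranks of the host up by $r$. We adjoin graphs of *different* treedepths at different vertices. This lets us prescribe a separate lower bound, or *floor*, for the rank of each vertex.

With floors, rankings can do binary arithmetic. Cutting a path on $2^b$ vertices costs one rank, but the position of the cut carries $b$ bits. Thus $k$ cuts can carry about $k^2$ bits. We build one gadget that forces such cuts and another that compares the resulting numbers.

The comparison gadget uses the view of visible ranks as binary digits from the tree-ranking algorithms [8, 12]. Forcing a separator to the top by attaching heavy, well-connected subgraphs is also done in [4, 9]. The routing in Section 5 follows the idea of Clos networks [5].

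## 2. Floors

A *floored graph* is a graph in which each vertex $v$ has a positive integer *floor* $\rho(v)$. It is *$h$-rankable* if it has a ranking $\varphi$ with $\rho(v)\le\varphi(v)\le h$ for all $v$. This property passes to subgraphs, and it holds if and only if it holds for every component. We use three elementary facts.

- **(F1)** If $H-S$ is $h$-rankable and all floors in $S$ are at most $h+1$, then $H$ is $(h+|S|)$-rankable. (Give $S$ distinct new ranks.)
- **(F2)** If $H$ is connected and $v$ has floor $h$, then $H$ is $h$-rankable if and only if $H-v$ is $(h-1)$-rankable. (The vertex $v$ must be the only one of rank $h$.)
- **(F3)** For $a,b\ge0$, a path on $\ell$ vertices, all of floor $a+1$, is $(a+b)$-rankable if and only if $\ell<2^b$. (The path has treedepth $\lceil\log_2(\ell+1)\rceil$.)

**Lemma 4 (adjoining).** Let $H$ be a floored graph. For each vertex $v$, let $L_v$ be a connected rooted graph of treedepth $\rho(v)$ whose treedepth drops when the root is deleted. Form an ordinary graph $G$ from the disjoint union of these graphs and $H$ by identifying the root of each $L_v$ with $v$. Then $\mathrm{td}(G)\le k$ if and only if $H$ is $k$-rankable.

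*Proof.* Given a ranking of $G$ with ranks at most $k$, let $\varphi(v)$ be the highest rank on $L_v$. Then $\rho(v)\le\varphi(v)\le k$. For a connected subgraph $C$ of $H$, the graph $C\cup\bigcup_{v\in C}L_v$ is connected, so $\varphi$ has a unique maximum on $C$.

Conversely, take a ranking showing that $H$ is $k$-rankable, and rank each $L_v-v$ with ranks below $\rho(v)$. Let $C$ be a connected subgraph of $G$. If $C$ avoids $H$, it lies in one $L_v-v$. Otherwise $C\cap H$ is connected, and whenever $C$ meets $L_v-v$ it also contains $v$, which has higher rank than all of $L_v-v$. In both cases the maximum on $C$ is unique. ∎

The adjoined graphs can trade size for width.

**Lemma 5.** For all $r,t\ge1$ there is an explicit connected rooted graph $L(r)$ of treedepth $r$ whose treedepth drops when the root is deleted. It has at most $2t\cdot2^{r/t}$ vertices and pathwidth less than $2t$.

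*Proof.* Fix $t$, let $L(0)$ be empty, and write $r=jt+s$ with $1\le s\le t$. Take a row of $2^{j+1}-1$ cliques and join consecutive cliques completely. The middle clique has size $s$ and contains the root. All other cliques have size $t$. The size and pathwidth bounds are immediate.

Deleting the middle clique leaves two copies of $L(jt)$, which by induction have treedepth $jt$. So the treedepth is at most $r$, and at most $r-1$ without the root.

For the lower bound, take any ranking. Repeatedly delete the vertex of highest rank until some clique $Q$ of the row is exhausted. The graph is connected before each deletion, so each deleted vertex has a rank used nowhere else. The clique $Q$ has at least $s$ vertices and is disjoint from one of the two copies of $L(jt)$. Hence at least $s+jt$ ranks are used. ∎

## 3. Two gadgets

An *$A$–$A'$ separator* is a vertex set meeting every path from $A$ to $A'$. It may intersect $A\cup A'$.

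**Lemma 6 (forced cut).** Let $F$ be a floored graph with floors at most $h$. Let $A,A'\subseteq V(F)$ be joined by $e\le6$ vertex-disjoint paths. Form $F^+$ by adding disjoint cliques $K$ and $K'$, each with $13-e$ vertices of floor $h+1$, and joining $K$ completely to $A$ and $K'$ completely to $A'$.

- (i) If $F$ has an $A$–$A'$ separator $S$ of size $e$ with $F-S$ $h$-rankable, then $F^+$ is $(h+13)$-rankable.
- (ii) If $F^+$ is $(h+13)$-rankable, then $F$ has an $A$–$A'$ separator $S$ of size $e$ such that every component of $F-S$ meeting $A\cup A'$ is $h$-rankable.

*Proof.* (i) The two cliques lie in different components of $F^+-S$. By (F1), each component is $(h+13-e)$-rankable. Apply (F1) again to add $S$.

(ii) Fix a ranking showing that $F^+$ is $(h+13)$-rankable, and start with $S=\emptyset$. While $K\setminus S$ and $K'\setminus S$ are nonempty and lie in one component of $F^+-S$, add the highest-ranked vertex of that component to $S$.

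The components considered are nested and all meet $K$. So the vertices of the final set $S$ have distinct ranks, all at least $h+1$ and all higher than the ranks on $K\setminus S$. Thus $S\cup K$ has distinct ranks in $\{h+1,\dots,h+13\}$. The same holds for $S\cup K'$. Hence
$$|S\setminus K|\le e,\qquad |S\setminus K'|\le e. \tag{1}$$

In particular, $S$ contains at most $e<13-e$ vertices of each clique. So the process stopped because the two cliques were separated. Therefore $S\cap V(F)$ is an $A$–$A'$ separator, and it has at least $e$ vertices. By (1), $S\subseteq V(F)$ and $|S|=e$. Consequently $S\cup K$ uses every rank in $\{h+1,\dots,h+13\}$.

Let $C$ be a component of $F-S$ meeting $A$, and let $r$ be its highest rank. The set $C$ lay in every component considered above, so $r$ is lower than all ranks on $S$. If $r>h$, then some $z\in K$ has rank $r$. But $C\cup\{z\}$ is connected and would have two vertices of highest rank. So $r\le h$. The argument for $A'$ is symmetric. ∎

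A *spider* consists of a *centre* of floor 1 and pendant paths called *legs*, which may be empty. Each leg has an *offset* $a\ge0$, and all its vertices have floor $a+2$. A leg with $\ell$ vertices and offset $a$ has *weight* $\ell\,2^a$.

**Lemma 7 (comparison).** Suppose all legs of a spider have weight less than $2^\beta$. Let $\nu_i$ be the number of legs whose weight has binary digit 1 in position $i$. The spider is $(\beta+1)$-rankable if and only if $(\nu_{\beta-1},\dots,\nu_0)$ is lexicographically at most $(1,\dots,1)$.

*Proof.* We use induction on $\beta$. If $\beta=0$, the spider is just its centre. Let $\beta\ge1$, and call a leg *heavy* if its weight is at least $2^{\beta-1}$. There are $\nu_{\beta-1}$ heavy legs. By (F3), every other leg is $\beta$-rankable.

A heavy leg has offset $a\le\beta-1$. Its *tip* consists of its $2^{\beta-1-a}$ vertices farthest from the centre. By (F3), a tip is not $\beta$-rankable, but it becomes so when an end vertex is removed.

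If no leg is heavy, give the centre rank $\beta+1$. If two legs are heavy, each needs a vertex of rank $\beta+1$, which is impossible.

Suppose exactly one leg is heavy, and let $\Sigma'$ be the spider with that tip removed. If the spider is $(\beta+1)$-rankable, then its only vertex of rank $\beta+1$ lies in the tip, so $\Sigma'$ is $\beta$-rankable. The converse follows from (F1), with $S$ consisting of the tip vertex nearest the centre. All weights in $\Sigma'$ are less than $2^{\beta-1}$, and $\nu_{\beta-2},\dots,\nu_0$ are unchanged. Apply the induction hypothesis to $\Sigma'$. ∎

## 4. From inequalities to treedepth

### 4.1 Systems and layouts

A *system* has two kinds of variables.

- A *bit* $x$ takes a value in $\{0,1\}$. Its *literals* are $x$ and $1-x$.
- A *register* of length $\lambda\ge1$ takes a value in $\{0,1\}^\lambda$. It may be declared *nonzero*, which excludes the all-zero value.

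The constraints are inequalities $u\le v$. Here $u$ and $v$ are concatenations of literals and registers, have the same positive length, and are read as binary numbers. The *offset* $a_o$ of an occurrence $o$ of a variable is the number of binary positions to its right in its word. We require:

- every bit occurs at least once and at most six times;
- every register occurs exactly twice, once on a left side and once on a right side, with the same offset.

A *layout* is a rooted forest $T$ whose leaves are the inequalities and whose other nodes are the variables. Each variable must be an ancestor of every inequality in which it occurs. Roots have depth 0, and the *height* is the maximum depth. An inequality $I$ is *active* at the nodes of the path from $I$ to the highest variable occurring in $I$. The *width* of $T$ is the maximum number of inequalities active at one node.

**Proposition 8.** Suppose we are given:

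- a system of total length $N$, with inequalities of length at most $\Lambda$ and registers of length at most $b$;
- a layout $T$ of height $d$ and width $\omega$;
- an integer $t\ge1$.

Put $k=\Lambda+1+13d$. In time $(Nkt\,2^{b+k/t})^{O(1)}$ one can construct a graph $G$ such that the system is satisfiable if and only if $\mathrm{td}(G)\le k$. Moreover,
$$\mathrm{tw}(G)=O(\omega+t),\qquad \mathrm{pw}(G)=O\big((\omega+t)(\mathrm{pw}(T)+1)\big).$$

The rest of this section proves the proposition. Give each node $x$ of $T$ the *budget*
$$h_x=k-13\,\mathrm{depth}(x)\ \ge\ \Lambda+1.$$
Suppose an occurrence of length $\lambda$ has numerical value $z$ under an assignment. Its *load* is $z$ if it is on a left side, and $2^\lambda-1-z$ if it is on a right side.

### 4.2 Selectors

For a variable $x$, put $h=h_x-13$. This is the budget of its children, so $h\ge\Lambda+1$. We build a floored graph called the *selector* of $x$. It contains disjoint induced paths called *arms*, one for each occurrence of $x$. Each arm runs from an *outer end* to an *inner end*.

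To *cut an arm at $\ell$* is to delete its $(\ell+1)$-st vertex, counted from the outer end. The first $\ell$ vertices then form its *stub*. After every arm is cut, the *core* is what remains of the selector apart from the stubs.

Selectors will have the following properties.

- **(S1)** All floors are at most $h$, and the pathwidth is $O(1)$. Each vertex of arm $o$ other than its inner end has floor $a_o+2$ and has no neighbour in the selector outside that arm.
- **(S2)** For every value of $x$, cutting each arm at its load leaves an $h$-rankable core.
- **(S3)** If cutting each arm $o$ at $\ell_o$ leaves an $h$-rankable core, then some value of $x$ gives every occurrence $o$ a load at most $\ell_o$.

**Selector of a bit.** Each arm $o$ has two vertices: an outer end of floor $a_o+2$ and an inner end of floor $h$. The occurrences form two possibly empty classes, those with load $x$ and those with load $1-x$. Join any two inner ends from different classes.

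The core consists of the inner ends of the arms cut at 0. It is $h$-rankable exactly when it has no edge, that is, when all arms of one class are cut at 1. This gives (S2) and (S3). The selector has at most 12 vertices, and (S1) holds.

**Selector of a register.** Let the register have length $\lambda$ and offset $a$, so $a+\lambda+1\le h$. Put $\eta=1$ if it is declared nonzero and $\eta=0$ otherwise. The arm of the left occurrence has $2^\lambda+\eta$ vertices, and the arm of the right occurrence has $2^\lambda-\eta$ vertices. All these vertices have floor $a+2$. Join the two inner ends. For each $r=a+\lambda+2,\dots,h$, add a vertex of floor $r$ adjacent to both inner ends. Deleting the inner ends leaves a union of paths, and (S1) holds.

Cut the left arm at $\ell$ and the right arm at $\ell'$. The arm vertices in the core form a path $R$ on $2^{\lambda+1}-2-\ell-\ell'$ vertices. If $R$ is empty, the core is edgeless and $h$-rankable. Otherwise $R$ contains an inner end. Applying (F2) to the added vertices in decreasing order of floor then shows that the core is $h$-rankable if and only if $R$ is $(a+\lambda+1)$-rankable. By (F3), in both cases the core is $h$-rankable if and only if
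$$\ell+\ell'\ge2^\lambda-1.$$

For an allowed value $z\in[\eta,2^\lambda-1]$, the cuts at $z$ and $2^\lambda-1-z$ exist, which gives (S2). For (S3), take $z=2^\lambda-1-\ell'$. This value is allowed because $0\le\ell'\le2^\lambda-\eta-1$, and it satisfies $z\le\ell$.

### 4.3 The floored graph

We build a floored graph $H$ as follows.

For each inequality $I$ of length $\mu$, create a centre $c_I$ of floor 1. Give it one single-vertex *padding leg* of each offset $\mu,\dots,h_I-2$. Put $K_I=\{c_I\}$.

For each variable $x$ with $e_x$ occurrences, create its selector. Join the outer end of each arm to the centre of the inequality containing that occurrence. Create cliques $K_x$ and $K'_x$, each with $13-e_x$ vertices of floor $h_x-12$. Join them completely to the following sets, respectively:

- $A_x$, consisting of the outer ends of the selector and the sets $K_y$ for all children $y$ of $x$;
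- $A'_x$, consisting of the inner ends of the selector and all its vertices outside the arms.

Let $T_x$ be the subtree rooted at $x$. Let $H_x$ be the subgraph of $H$ induced by the vertices created for nodes of $T_x$. By induction from the leaves, $H_x$ is connected and has floors at most $h_x$.

Let $\alpha$ be an assignment to the proper ancestors of $x$. Define $H_x^\alpha$ by adding legs to $H_x$: for each occurrence $o$ of such an ancestor in an inequality $I$ of $T_x$, attach to $c_I$ a leg of offset $a_o$ whose number of vertices is the load of $o$ under $\alpha$.

**Claim.** $H_x^\alpha$ is $h_x$-rankable if and only if $\alpha$ extends to the variables of $T_x$ so as to satisfy all inequalities of $T_x$.

*Proof.* We use induction from the leaves.

Suppose $x$ is an inequality $u\le v$ of length $\mu$. Then $H_x^\alpha$ is a spider, and we apply Lemma 7 with $\beta=h_x-1$. Padding gives $\nu_i=1$ for $\mu\le i<\beta$. For $i<\mu$ we have $\nu_i=u_i+1-v_i$, where $u_i,v_i$ are the binary digits under $\alpha$. The lexicographic condition therefore says exactly that $u\le v$.

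Now let $x$ be a variable and $h=h_x-13$. Put $F=H_x^\alpha-(K_x\cup K'_x)$. Then $H_x^\alpha$ is the graph $F^+$ of Lemma 6, with the arms as the $e_x$ disjoint $A_x$–$A'_x$ paths.

Suppose $S$ consists of one vertex from each arm. Then $F-S$ is the disjoint union of the core and one graph $F_y$ for each child $y$. The graph $F_y$ consists of $H_y$, the legs given by $\alpha$ at its centres, and the stubs of $x$ at its centres. The set $A_x\setminus S$ lies in the graphs $F_y$, and $A'_x\setminus S$ lies in the core. So $S$ is an $A_x$–$A'_x$ separator. Each $F_y$ is connected and meets $A_x$, and every component of the core meets $A'_x$.

Suppose a satisfying extension exists. Let $\alpha'$ be its restriction to $x$ and the ancestors of $x$, and cut the arms at their loads. The core is $h$-rankable by (S2). Each $F_y$ equals $H_y^{\alpha'}$ and is $h$-rankable by induction. By Lemma 6(i), $H_x^\alpha$ is $h_x$-rankable.

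Conversely, suppose $H_x^\alpha$ is $h_x$-rankable. Lemma 6(ii) gives a separator of size $e_x$, which must consist of one vertex from each arm. It also shows that the core and all $F_y$ are $h$-rankable. Extend $\alpha$ to $\alpha'$ by the value of $x$ from (S3). Then $H_y^{\alpha'}$ is a subgraph of $F_y$, so by induction $\alpha'$ has a satisfying extension in each $T_y$. These subtrees have disjoint sets of variables, so the extensions combine. ∎

Applying the claim at the roots shows that $H$ is $k$-rankable if and only if the system is satisfiable. Obtain $G$ from $H$ by Lemma 4, adjoining the graphs of Lemma 5 with parameter $t$. The graph $H$ has $O(N(2^b+k))$ vertices, and each adjoined graph has at most $2t\,2^{k/t}$ vertices. This proves the equivalence and the time bound in Proposition 8.

### 4.4 Width

Give each node $x$ of $T$ the bag
$$W_x=K_x\cup K'_x\cup K_{\mathrm{parent}(x)}\cup\{c_I: I\text{ is active at }x\},$$
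where undefined sets are empty. Its size is at most $\omega+39$.

At each variable $x$, attach a constant-width path decomposition of its selector, with $W_x$ added to every bag. At each inequality, do the same for its padding legs. This is a tree decomposition of each component of $H$. Indeed, each inequality is active on a path of $T$ that contains all its variables, and the bags $W_y$ containing the clique $K_x$ of a variable are those of $x$ and its children.

Next, for each $v\in V(H)$, attach a path decomposition of $L_v$ to a bag containing $v$, and add $v$ to all its bags. The result decomposes $G$ with width $O(\omega+t)$.

The underlying forest arises from $T$ by two rounds of attaching pendant paths. Each round increases pathwidth by at most 2. Take an optimal path decomposition of this forest and replace every node by the contents of its bag. This gives a path decomposition of $G$ of the claimed width. Proposition 8 is proved. ∎

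## 5. From formulas to inequalities

We partition the bits into *sites*. Each inequality will be *owned* by one site. We use two constructions.

**Checks.** Consider a list of clauses on the bits of one site. Write their literals consecutively as a word $u$. For each clause, create a nonzero register of the same length as the clause, and let $Z$ be the concatenation of these registers. The site owns the two inequalities
$$u\le Z,\qquad Z\le u.$$
The registers can be chosen to satisfy them if and only if every clause is true.

**Cables.** Let $u,u'$ be words of the same length $\mu$ on the bits of sites $P,P'$, which may be equal. Create two words $Z,Z'$ of length $\mu$, each made of $\lceil\mu/b\rceil$ fresh registers of length at most $b$. Add the inequalities
$$u\le Z,\quad Z'\le u\quad(\text{owned by }P),\qquad Z\le u',\quad u'\le Z'\quad(\text{owned by }P').$$
The registers can be chosen to satisfy them if and only if $u=u'$.

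In both constructions, every register occurs once on each side, with the same offset. Each use of a bit in $u$ or $u'$ creates two occurrences. So we obtain a system as long as every bit is used between one and three times.

### Proof of Theorem 3

Put $B=\lceil m/w\rceil$, $g=\lceil\sqrt w\,\rceil$ and $b=w$. Note that $B\ge w\ge3$.

*Step 1: sites and groups.* Split the clauses into at most $w$ lists of at most $B$ clauses, and create a site for each list. For every occurrence of a formula variable in a list, put a fresh copy of that variable in the site as a bit. Add one check for each list.

Order the copies of each formula variable and join consecutive copies by *wires*. A wire is an equality that remains to be enforced. There are at most $3m$ wires, and each site has at most $6B$ wire ends. Partition the sites into at most $g$ *groups* of at most $g$ sites each.

*Step 2: wires between groups.* For each pair of distinct groups, split the wires between them into bundles of size $B$ and at most one smaller bundle. For each bundle, create one new *relay site* in each of the two groups. For each wire $xy$ in the bundle, put a new bit $x'$ in the relay in the group of $x$, and a new bit $y'$ in the other relay. Replace $xy$ by the wires $xx'$ and $y'y$. Enforce all equalities $x'=y'$ of the bundle by one *global cable* between the relays.

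There are at most $3m/B+g^2=O(w)$ global cables. Each group had at most $6gB$ wire ends, so it receives at most $6g+g$ relays. It now has at most $8g$ sites.

*Step 3: wires within groups.* Every wire now lies within a group. Between any two sites of a group, possibly equal, there are at most $6B$ wires. Enforce them by at most six *local cables* of length at most $B$. Each group has at most $6(8g)^2=O(w)$ local cables.

An original bit is used once in a check and at most twice in cables. A relay bit is used twice. So we have a system, and it is satisfiable if and only if the formula is. Its total length is $m^{O(1)}$. Its inequalities have length at most $\Lambda=3B$, and its registers have length at most $w$.

*The layout.* Arrange the nodes in four levels, skipping any empty path.

1. At the top, put a path of all registers of global cables.
2. Below its last node, put one path for each group, consisting of the registers of that group's local cables.
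3. Below the last node of each group path, put one path for each site of the group, consisting of its bits and check registers.
4. Below the last node of each site path, put the inequalities owned by the site as leaves.

Every variable is an ancestor of the inequalities containing it. A cable has $O(B/w)$ registers, so each of these paths has $O(B)$ nodes. Thus the height is $O(B)$.

On the top path, only inequalities of global cables are active, and there are $O(w)$ of these. At any other node, all active inequalities are owned by sites of one group. A group owns $O(w)$ inequalities in total. So the width is $O(w)$. Each component of the layout arises from a path by at most three rounds of attaching pendant paths, so the layout has pathwidth $O(1)$.

Apply Proposition 8 with $t=w$. It gives $k=\Theta(B)=\Theta(m/w)$ and $\mathrm{pw}(G)=O(w)$, in time $m^{O(1)}2^{O(w+m/w^2)}$. The polynomial factor is absorbed because $w+m/w^2\ge m^{1/3}$. ∎

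### Proof of Theorem 1

By ETH and the Sparsification Lemma [7], there is $\delta>0$ such that 3-SAT with $m$ clauses cannot be solved in time $O(2^{\delta m})$. Choose $C\ge1$ so that in Theorem 3 we have $k\le Cm/w$ and $\mathrm{pw}(G)\le Cw$, and so that both $n$ and the construction time are at most $2^{C(w+m/w^2)}$.

(a) Take $w=\lfloor\sqrt m\rfloor$. Then $k=O(\sqrt m)$ and $\log n=O(\sqrt m)$. The assumed algorithm would solve 3-SAT in time $2^{C'\varepsilon m+O(\sqrt m)}$ for an absolute constant $C'$. This is impossible if $\varepsilon<\delta/C'$.

(b) Suppose the running time is $f(p)\,n^{\varepsilon p^2+c}$ with $c\ge1$ and $\varepsilon\le\delta/(2C^3)$. Fix a constant $w\ge3$ with $cC/w^2\le\delta/2$. Then $p\le Cw$, so $f(p)$ is bounded by a constant. The total running time is
$$O\big(2^{\varepsilon C^3m+cCm/w^2}\big)=O(2^{\delta m}),$$
a contradiction.

(c) Take $w=\lfloor m^{\gamma/(1+\gamma)}\rfloor$. Then $k^{1+\gamma}=\Theta(m)$ and $\mathrm{pw}(G)=O(k^\gamma)$. Both $n$ and the construction time are $2^{o(m)}$. The assumed algorithm would solve 3-SAT in time $2^{o(m)}$. ∎

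### Proof of Theorem 2

We reduce from CLIQUE, which is W[1]-hard parameterized by the clique size $\kappa$ [6]. After adding isolated vertices, at most doubling the order, we may assume that the input graph has vertex set $\{0,1\}^\lambda$. We may also assume $2\le\kappa\le2^\lambda$.

Take $\kappa\lambda$ Boolean variables forming words $x_1,\dots,x_\kappa$ of length $\lambda$. For all $i<j$ and all ordered pairs $(p,q)$ of equal or nonadjacent vertices, write the clause of length $2\lambda$ expressing $(x_i,x_j)\ne(p,q)$. These $M=2^{O(\lambda)}$ clauses are simultaneously satisfiable if and only if there is a $\kappa$-clique.

Create a row of $M$ sites, one for each clause. Each site has its own copy of all $\kappa\lambda$ variables and a check for its clause. Join consecutive sites by a cable equating their copies, with $b=2\lambda$. Every bit is used between one and three times, and every cable has $O(\kappa)$ registers. We may take $\Lambda=\kappa\lambda$.

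Lay out an interval of sites recursively. For a single site, use a path of its bits and its check register, with its at most six inequalities as leaves below. For a longer interval, use a path of the registers of its middle cable, with the layouts of the two halves below.

The height is $O(\kappa\log M+\kappa\lambda)=O(\kappa\lambda)$. On the path of a longer interval, every active inequality belongs to its middle cable or to one of the at most two cables leaving the interval. So the width is $O(1)$.

Apply Proposition 8 with $t=\kappa$. Since $b+k/t=O(\lambda)$, the construction takes polynomial time. It produces an equivalent instance of TREEDEPTH of treewidth $O(\kappa)$. ∎

**Remark.** These bounds concern exact computation. They do not decide whether treedepth has a constant-factor approximation in time $2^{O(k)}n^{O(1)}$, a question raised in [11].
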